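\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ns}[1]{\lVert #1\rVert_*}
\DeclareMathOperator{\dv}{div}

\title{\Large Hydrodynamic limit for mass-action reaction networks\\ of arbitrary order}
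\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive reaction--diffusion systems with mass-action kinetics from the stochastic particle model on a lattice, with a bounded mean number of particles per site, for all times and in every dimension. The result covers all complex balanced networks, with no restriction on the number of species, the diffusivities or the order of the reactions. The obstacle is that the entropy bound, which is the only estimate at hand, does not control the reaction rates. We apply cut-off functions to local averages of the particle numbers, and we alternate averaging and cutting off along a finite sequence of length scales. Together with the entropy bound, this gives strong compactness of the coarse-grained concentrations in $L^1$. Every limit is almost surely a renormalized solution in the sense of Fischer. For complex balanced networks, the particle system converges in probability to the positive classical solution as long as there is one.
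\end{abstract}

\section{Introduction}

Reaction--diffusion systems with mass-action kinetics are the standard continuum description of chemical species that diffuse and react. Our aim is to derive them from the random motion of individual molecules, for networks of arbitrary size and order.

\subsection{Motivation}
In a well-stirred vessel, the law of mass action is a law of large numbers \cite{Kur72}. When space matters, the usual stochastic model lets molecules perform random walks on a lattice and react when they occupy the same site. This model is known as the reaction--diffusion master equation. It is widely used in chemistry and cell biology on the understanding that its large-scale behaviour is described by the reaction--diffusion system.

The question is also of analytic interest. For general entropy-dissipating networks with unequal diffusivities, the available global solutions are the renormalized solutions of Fischer \cite{Fis15}; see \cite{CJ17,FFKT21} for extensions. Their definition does not require the reaction terms to be integrable. One would like to know whether this notion is the one that the particle system produces.

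\subsection{The mathematical model}
We consider $P$ species with diffusivities $D_i>0$, and finitely many reactions $\alpha_r\to\beta_r$ with stoichiometric vectors $\alpha_r,\beta_r\in\N_0^P$ and rate constants $k_r>0$. Let $m\ge1$ be an integer that bounds the orders $|\alpha_r|$. A configuration is a map $\eta:\Lambda_N\to\N_0^P$, where $\Lambda_N=\{0,\dots,N-1\}^d$ and $d\ge1$. The microscopic model is the Markov chain $(\eta_t)$ with generator $N^2\cL_0+\cL_R$, where
\begin{subequations}\label{micro}
\begin{align}
\cL_0g(\eta)&=\sum_{i=1}^P\sum_{z\in\Lambda_N}\sum_{z'\sim z}D_i\,\eta_i(z)\,
\big[g(\eta-\one_{i,z}+\one_{i,z'})-g(\eta)\big],\\
\cL_Rg(\eta)&=\sum_r\sum_{z\in\Lambda_N}k_r\,(\eta(z))_{\alpha_r}\,
\big[g(\eta+(\beta_r-\alpha_r)\one_z)-g(\eta)\big].
\end{align}
\end{subequations}
Here $z'$ runs over the neighbours of $z$ in $\Lambda_N$, the configuration $\one_{i,z}$ consists of one particle of species $i$ at $z$, and $(n)_\alpha=\prod_i n_i(n_i-1)\cdots(n_i-\alpha_i+1)$. The expected macroscopic model on $\Omega=(0,1)^d$ is
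\begin{equation}\label{macro}
\partial_tu_i=D_i\Delta u_i+R_i(u),\qquad R(u)=\sum_rk_ru^{\alpha_r}(\beta_r-\alpha_r),
\end{equation}
with no-flux boundary conditions and $u(0)=u^0$. We justify the passage from \eqref{micro} to \eqref{macro} as $N\to\infty$ in Theorems \ref{thm_tight}, \ref{thm_limit} and \ref{thm_lln}.

\subsection{Previous contributions}
Laws of large numbers in which the number of particles per site tends to infinity go back to \cite{AT80,Kot88}. They compare the particle system with a bounded solution of the limit equation. For a bounded number of particles per site, reaction--diffusion equations were derived in \cite{DFL86} under an exclusion rule, so that all rates are bounded. One species with polynomial rates and a dominant death term was treated in \cite{BDPP87}; see also \cite{DP91,Blo94}. The entropy methods of \cite{GPV88,Yau91} were applied to one and two reacting species in \cite{Mou96,Per00}, under restrictions on the growth of the rates. For reactions of order at most two that act over a macroscopic distance, mean-field limits are proved in \cite{LLN20,IMS22}. In kinetic theory, renormalized solutions of the Boltzmann equation were obtained from a stochastic particle model in \cite{Rez04}.

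To our knowledge, the hydrodynamic limit of \eqref{micro} has been open for general networks. This includes a single reversible reaction with arbitrary stoichiometry and unequal diffusivities, even on the interval of existence of a smooth solution. We prove it for a class that contains all complex balanced networks, without assuming any regularity of the limit.

\subsection{Mathematical challenge}
The relative entropy with respect to a product of Poisson measures bounds the mean of $|\eta|\log|\eta|$, whereas the reaction rates grow like $|\eta|^m$. For $m\ge2$, the function $|\eta|^m$ has no exponential moments under a Poisson law. Hence the entropy inequality cannot remove large occupation numbers, as it does in \cite{KL99}. The same lack of integrability is present in \eqref{macro}.

It is therefore natural to study a bounded function of the particle density in a block of side $\ell$. A heuristic count shows that no single $\ell$ will do. The It\^o correction for such a function has size $N^2\ell^{-d-2}$, so we need $\ell\gg N^{2/(d+2)}$. However, a block of bounded density may carry $\ell^d$ particles on one site. The entropy production allows a fraction $N^{-2}\ell^{-d}$ of such sites, and they contribute $N^{-2}\ell^{d(m-1)}$ to the mean reaction rate. Both errors can be small only if $m<2+2/d$.

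\subsection{Main idea}
Our starting point is the compactness argument that Bhattacharya \cite{Bha24} used to homogenize the Poisson--Nernst--Planck equations. There, the evolution equation is used only for a cut-off of the concentration at height $K$. The cut-off is bounded in $H^1\cap L^\infty$ and its time derivative in the dual space, which controls its time increments. The part that was cut off is $O(1/\log K)$ by the entropy bound. We follow this scheme in Theorem \ref{thm_tight}.

The main work is to find a cut-off of the particle density that obeys such an equation. We choose lengths $\ell_1\ll\dots\ll\ell_J\ll N$ and decreasing heights, and we average and cut off in turn; see \eqref{nested}. The first length is so small that local equilibrium controls the reaction rates (Lemma \ref{lem_local}). The last is so large that the It\^o correction vanishes. At an intermediate length the It\^o correction is large, but it occurs only where the cut-off is nonlinear. This region affects the next step only if the surrounding block has a much lower density. Such a contrast cannot be caused by equilibrium fluctuations, so it is paid for by entropy production (Proposition \ref{prop_cut}). This nested construction is the new ingredient of the paper.

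Several other tools are borrowed. Vector-valued cut-offs with small second derivatives, and the removal of the resulting defect by a chain rule, are due to Fischer \cite{Fis15}. Testing with time increments goes back to \cite{AL83}. The use of entropy production and the one-block estimate come from \cite{GPV88}. Sequences of growing block sizes, with linear averages, appear for instance in \cite{GJ14}.

\subsection{Outline of the paper}
Section \ref{sec_micro} contains the assumptions and the entropy bound. In Section \ref{sec_est} we construct the cut-offs and derive their equation. Strong compactness is proved in Section \ref{sec_conv}, and the limit is identified in Section \ref{sec_macro}. Three auxiliary lemmas are collected in the Appendix.

\subsection{Function spaces and notations}

(1) On $\R^P$, $|\cdot|$ is the $\ell^1$ norm, which is additive on $\R_+^P=[0,\infty)^P$. We put $D=\operatorname{diag}(D_i)$.

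(2) For functions on $\Z^d$ we write $\nabla_ag(x)=g(x+e_a)-g(x)$, $\dv F(x)=\sum_a(F^a(x)-F^a(x-e_a))$ and $\Delta=\dv\nabla$. Further, $\nabla^N=N\nabla$ and $\dv^N=N\dv$. For functions of a continuous variable, the derivatives are the usual ones.

(3) The average of a $2N$-periodic function on $\Z^d$ is $\av{g}$. We identify $g$ with the step function $g(\lfloor N\,\cdot\rfloor)$ on the torus $\T=(\R/2\Z)^d$, which carries the normalized Lebesgue measure.

(4) The time $T>0$ is arbitrary and fixed. For a random field $g$ we set $\ns{g}=\E\int_0^T\av{|g|}\,dt$.

(5) A transition $\omega$ is a \emph{jump} or a \emph{reaction}. Its rate in $\cL_0$ or $\cL_R$ is $r_\omega$, and $\delta_\omega g$ is the resulting increment of a function $g$ of the configuration.

(6) Positive constants $c,C$ depend only on the data and $T$. Constants $C_K$ may also depend on the height $K$. Estimates are stated for large $N$, and $o(1)$ refers to $N\to\infty$ with $K$ fixed.

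\section{The microscopic problem}\label{sec_micro}

\subsection{Geometry of the lattice}
Let $\pi:\Z^d\to\Lambda_N$ be the folding map. In each coordinate it is $2N$-periodic, equals $x$ for $0\le x<N$ and equals $2N-1-x$ for $N\le x<2N$. We extend configurations to $\Z^d$ by $\eta(y)=\eta(\pi y)$. Then $\cL_0\eta(y)=D\Delta\eta(y)$ for all $y\in\Z^d$. A jump from $z$ to $z'$ moves one particle from each point of $\pi^{-1}(z)$ to a neighbouring point.

\subsection{Assumptions on the data}
\begin{itemize}
\item[(A1)] There are $\bar c\in(0,\infty)^P$ and $C_0\ge0$ such that
\[
\sum_rk_r\big[\bar c^{\,\alpha_r-\beta_r}(n)_{\beta_r}-(n)_{\alpha_r}\big]\le C_0(1+|n|)\qquad\text{for all }n\in\N_0^P.
\]
\item[(A2)] Let $\nu$ be the law under which the $\eta_i(z)$, $z\in\Lambda_N$, are independent Poisson variables with means $\bar c_i$. The relative entropy of the law of $\eta_0$ with respect to $\nu$ is at most $CN^d$.
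\item[(A3)] There is $u^0\in L^1(\Omega;\R_+^P)$ such that $N^{-d}\sum_{z\in\Lambda_N}\eta_0(z)\psi(z/N)\to\int_\Omega u^0\psi$ in probability, for all $\psi\in C(\overline\Omega)$.
\end{itemize}
We extend $u^0$ to $\T$ by even reflection.

\begin{remark}\label{rem_cb}
The network is \emph{complex balanced} if there is $\bar c\in(0,\infty)^P$ with
\[
\sum_{r:\,\beta_r=\gamma}k_r\bar c^{\,\alpha_r}=\sum_{r:\,\alpha_r=\gamma}k_r\bar c^{\,\alpha_r}\qquad\text{for all }\gamma\in\N_0^P.
\]
In that case the coefficient of each $(n)_\gamma$ in (A1) vanishes, so (A1) holds with $C_0=0$. This is the invariance of $\nu$ found in \cite{ACK10}. All networks with detailed balance are included, in particular every single reversible reaction. Condition (A1) is preserved if one adds irreversible reactions with $|\beta_r|\le1$.

Conditions (A2) and (A3) hold if $|u^0|\log(1+|u^0|)$ is integrable and the initial occupation numbers are independent Poisson variables whose means are the cell averages of $u^0$.
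\end{remark}

\subsection{Existence of the process and entropy bound}
Let $f_t$ be the density of the law of $\eta_t$ with respect to $\nu$. For $y\in\Z^d$ put
\[
\cD_t(y)=\sum_{i,a}\bar c_i\int\Big(\sqrt{f_t(\eta+\one_{i,\pi(y+e_a)})}-\sqrt{f_t(\eta+\one_{i,\pi y})}\Big)^2d\nu .
\]
For complex balanced networks, the non-explosion in the next statement is known from \cite{ACKK18}.

\begin{proposition}\label{prop_ent}
The chain \eqref{micro} does not explode. For all $A>0$,
\begin{gather}
\Pb\Big(\sup_{t\le T}\av{|\eta_t|}>A\Big)\le \frac CA,\label{mass}\\
\sup_{t\le T}\E\av{|\eta_t|\log(1+|\eta_t|)}\le C,\qquad\int_0^T\av{\cD_t}\,dt\le CN^{-2}.\label{ent}
\end{gather}
\end{proposition}
\begin{proof}
Let $\|\eta\|$ be the total number of particles and $\Sigma_n=\{\|\eta\|\le n\}$. Collapsing the complement of $\Sigma_n$ to an absorbing state $\dagger$ gives a finite chain, with rates $\kappa(\eta,\eta')$. Define a measure $\tilde\nu$ by $\tilde\nu=\nu$ on $\Sigma_n$ and
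\[
\tilde\nu(\dagger)=\nu(\Sigma_n^c)+\sum_{\eta\in\Sigma_n}\nu(\eta)\kappa(\eta,\dagger).
\]
Only reactions lead to $\dagger$. They change $\|\eta\|$ by a bounded amount, and their total rate is at most $CN^d(1+\|\eta\|)^m$. Since $\nu(e^{2\|\eta\|})\le e^{CN^d}$, we get $\tilde\nu(\dagger)\le e^{C_1N^d-n}$. We take $n\ge2C_1N^d$, so that $\tilde\nu(\dagger)\le e^{-n/2}$.

Let $\tilde f_t$ be the density of the finite chain and $H(t)=\tilde\nu(\tilde f_t\log\tilde f_t)\ge-\log2$. By (A2) and the log-sum inequality, $H(0)\le CN^d$. The inequality $a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2$ gives
\[
H'(t)+\sum_{\eta,\eta'}\tilde\nu(\eta)\kappa(\eta,\eta')\Big(\sqrt{\tilde f_t(\eta')}-\sqrt{\tilde f_t(\eta)}\Big)^2\le\tilde\nu(\tilde f_t\,\Theta),
\]
where $\tilde\nu(\eta)\Theta(\eta)=\sum_{\eta'}[\tilde\nu(\eta')\kappa(\eta',\eta)-\tilde\nu(\eta)\kappa(\eta,\eta')]$. Clearly $\Theta(\dagger)\le1$. The jumps are reversible for $\nu$ and do not contribute. On $\Sigma_n$, reaction $r$ at site $z$ contributes at most $k_r[\bar c^{\,\alpha_r-\beta_r}(\eta(z))_{\beta_r}-(\eta(z))_{\alpha_r}]$. So $\Theta\le C_0(N^d+\|\eta\|)$ on $\Sigma_n$ by (A1).

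The entropy inequality $\tilde\nu(\tilde f_tg)\le H(t)+\log\tilde\nu(e^g)$, with $g=\|\eta\|\one_{\Sigma_n}$, bounds the right-hand side by $C_0H(t)+CN^d$. By Gr\"onwall's lemma, $H(t)$ and the time integral of the sum are at most $CN^d$. The same inequality with $g=\frac n2\one_\dagger$ shows that $\dagger$ is reached by time $T$ with probability at most $CN^d/n$. This proves \eqref{mass} and excludes explosion.

As $n\to\infty$ we have $\tilde f_t\to f_t$ pointwise. Fatou's lemma and the Poisson identity
\begin{equation}\label{poisson}
\nu\big(\eta_i(z)g(\eta)\big)=\bar c_i\,\nu\big(g(\eta+\one_{i,z})\big)
\end{equation}
give $\nu(f_t\log f_t)\le CN^d$ and the bound for $\cD_t$. The remaining bound follows from the entropy inequality, because $\exp(\frac12|\eta(z)|\log(1+|\eta(z)|))$ is $\nu$-integrable.
\end{proof}

\subsection{The coarse-grained concentrations}
Fix an integer $J\ge2$ with $(5/6)^J\,(2m(4d+5)+2d+4)\le1$. Put
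\[
\ell_j=N^{(5/6)^{J+1-j}}\quad(1\le j\le J+1),\qquad\theta_0=1,\qquad\theta_j=\ell_j^{-5/2}\quad(1\le j\le J).
\]
Thus $\ell_{J+1}=N$, and for $1\le j\le J$,
\begin{equation}\label{scales}
\ell_j^{-d-2}\le\ell_j^{-1/2}\theta_j,\qquad\ell_{j+1}^2\theta_j=\ell_j^{-1/10}.
\end{equation}
Let $\rho_j$ be the probability kernel on $\Z^d$ proportional to $\prod_a\exp(-(1+x_a^2/\ell_j^2)^{1/2})$, and let $\bar\rho_j=\rho_j*\dots*\rho_1$. Both $\rho=\rho_j$ and $\rho=\bar\rho_j$ satisfy
\begin{equation}\label{kernel}
\ell_j|\nabla\rho|+\ell_j^2|\nabla\nabla\rho|\le C\rho,\qquad\sum_{\pi y=z}\rho(x-y)\le C\ell_j^{-d}.
\end{equation}
In particular, their values at neighbouring points are comparable. We define
\[
V_0=\eta,\qquad V_j=\bar\rho_j*\eta,\qquad q_j=(1+|V_j|)^{1/2},\qquad u^N=V_J .
\]
So $u^N$ is an average of the particle numbers over a macroscopic distance $N^{-1/6}$. For Lipschitz functions $\psi$ on $\T$,
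\begin{equation}\label{empirical}
\Big|\int_\T(u^N-\eta)\psi\Big|\le CN^{-1/6}\operatorname{Lip}(\psi)\,\av{|\eta|}.
\end{equation}
By \eqref{ent} and Jensen's inequality, for $K\ge4$ and $0\le j\le J$,
\begin{equation}\label{tail}
\sup_{t\le T}\E\av{q_j^2\,\one_{\{|V_j|\ge K/2\}}}\le\frac{C}{\log K}.
\end{equation}

\section{Uniform estimates for the microscopic process}\label{sec_est}

\subsection{Estimates for the linear averages}
The next lemma splits the squared gradient into a deterministic noise level $\theta_j$ and a part controlled by the entropy production.

\begin{lemma}\label{lem_grad}
For $1\le j\le J$ there is a periodic field $Y_j\ge N^{-2}$ with $\ns{Y_j}\le CN^{-2}$ and
\begin{equation}\label{grad}
\sum_i\frac{|\nabla V_{j,i}|^2}{\ell_j^{-d}+V_{j,i}}\le C(\theta_j+Y_j).
\end{equation}
In particular, $q_j^{-2}|\nabla V_j|^2+|\nabla q_j|^2\le C(\theta_j+Y_j)$.
\end{lemma}
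\begin{proof}
Fix $t,x,i$ and a direction $a$. Write $\ell=\ell_j$, $\rho=\bar\rho_j$, $\sigma=\theta_j^{1/2}$ and
\[
v=\ell^{-d}+V_{j,i}(x),\qquad g=\nabla_aV_{j,i}(x)=\sum_y\rho(x-y)\nabla_a\eta_i(y),\qquad S=g/\sqrt v .
\]
By \eqref{kernel}, $|g|\le Cv/\ell$, and a jump changes $v$ by at most $C\ell^{-d-1}$ and $g$ by at most $C\ell^{-d-2}$. Hence it changes $S$ by at most $C\ell^{-d-2}v^{-1/2}\le\sigma/2$. For $k\in\N_0$ let $\phi_k(s)=\operatorname{sgn}(s)(|s|-k\sigma)_+$ and $\Psi=\phi_k(S)/\sqrt v$. Every jump satisfies
\[
|\delta_\omega\Psi|\le\Psi^*:=C\ell^{-d-2}v^{-1}\one_{\{|S|\ge(k-1/2)\sigma\}}.
\]

Fix $y$. Denote by $f^-,\Psi^-$ the values of $f_t,\Psi$ at $\eta+\one_{i,\pi y}$, and by $f^+,\Psi^+$ their values at $\eta+\one_{i,\pi(y+e_a)}$. By \eqref{poisson}, $\E[\Psi\nabla_a\eta_i(y)]=\bar c_i\,\nu(f^+\Psi^+-f^-\Psi^-)$. Moreover,
\[
f^+\Psi^+-f^-\Psi^-=(\sqrt{f^+}-\sqrt{f^-})(\sqrt{f^+}\Psi^++\sqrt{f^-}\Psi^-)+\sqrt{f^+f^-}\,(\Psi^+-\Psi^-).
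\]
Put $n_y=\eta_i(y)+\eta_i(y+e_a)$. The Cauchy--Schwarz inequality and \eqref{poisson} yield
\[
\E[\Psi\nabla_a\eta_i(y)]\le\cD_t(y)^{1/2}\big(2\E[n_y\Psi^2]\big)^{1/2}+\tfrac12\E[n_y\Psi^*].
\]
We sum with the weights $\rho(x-y)$ and use $\sum_y\rho(x-y)n_y\le Cv$. The left-hand side becomes $I_k:=\E[S\phi_k(S)]$, which is finite since $S^2\le Cv$. As $\phi_k(S)^2\le S\phi_k(S)$, Young's inequality gives
\[
I_k\le C(\rho*\cD_t)(x)+C\ell^{-d-2}\,\Pb\big(|S|\ge(k-\tfrac12)\sigma\big).
\]
For $k\ge1$ the probability is at most $4I_{k-1}/\theta_j$. By \eqref{scales},
\[
I_0\le C\rho*\cD_t+C,\qquad I_k\le C\rho*\cD_t+C\ell^{-1/2}I_{k-1}.
\]
Since $\ell$ is a fixed power of $N$, there is a $k$ independent of $N$ with $I_k\le C\rho*\cD_t+N^{-2}$. Finally, $S^2\le4k^2\theta_j+2S\phi_k(S)$. We take $Y_j=N^{-2}+\sum_{i,a}S\phi_k(S)$ and use \eqref{ent}.
\end{proof}

\subsection{Construction of the cut-off functions}
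Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For $K\ge4$ put $\chi_K(s)=\chi(\log s/\log K)$ and $\tau_K(s)=\int_0^s\chi_K$. The function $\tau_K$ is concave and $\tau_K(s)\ge s\chi_K(s)$. Define $G_K:\R_+^P\to\R_+^P$ by
\[
G_K(u)=\chi_K(|u|)\,u+\big(\tau_K(|u|)-|u|\chi_K(|u|)\big)\,(1,0,\dots,0).
\]
Then $G_K(u)=u$ for $|u|\le K$, and $G_K$ is constant for $|u|\ge K^2$. Direct differentiation and the bound $\chi'^2\le C\chi$ give
\begin{equation}\label{G}
\begin{gathered}
\min(|u|,K)\le|G_K(u)|=\tau_K(|u|)\le\min(|u|,K^2),\\
|G_K'(u)|^2\le C\,\frac{1+|G_K(u)|}{1+|u|}\le C,\qquad|G_K''(u)|\le\frac{C}{(1+|u|)\log K}.
\end{gathered}
\end{equation}

Choose the heights $K_0=\lceil\ell_1^{4d+5}\rceil$ and $K_j=(\log N)^{3^{J-j}}$ for $1\le j\le J$. Note that $K_{j+1}^2/K_j\to0$. We define
\begin{equation}\label{nested}
W_0=G_{K_0}(\eta),\qquad U_j=\rho_j*W_{j-1},\qquad W_j=G_{K_j}(U_j)\qquad(1\le j\le J),
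\end{equation}
and the random sets
\[
\cA_j=\{|U_j|\le2K_j^2\},\qquad\cB_j=\{|U_j|\ge K_j/2\}.
\]
From \eqref{kernel}, \eqref{G} and induction, we have for every transition $\omega$
\begin{equation}\label{elem}
|U_j|\le|V_j|,\qquad|\nabla U_j|\le C|U_j|/\ell_j,\qquad|\delta_\omega U_j|\le C\ell_1^{-d}.
\end{equation}
With $U_0=\eta$, we also have $|W_j-U_j|\le2|V_j|\one_{\{|V_j|\ge K_j\}}$ for $j\ge0$. So \eqref{tail} gives
\begin{equation}\label{close}
\sup_{t\le T}\E\av{|U_J-u^N|}\to0 .
\end{equation}

Consider a segment from $U_j(x)$ to $U_j(x+e_a)$, or from $U_j(x)$ to $U_j(x)+\delta_\omega U_j(x)$. By \eqref{elem}, the quantity $1+|u|$ varies along it by a factor $1+o(1)$. Hence every average $M$ of $G_{K_j}'$ over such a segment, and also $M=G'_{K_j}(U_j)$, satisfies
\begin{equation}\label{M}
M=\mathrm{Id}\ \text{ off }\cB_j,\qquad M=0\ \text{ off }\cA_j,\qquad|M|^2(1+|U_j|)\le C(1+|W_j|).
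\end{equation}
On the same segments,
\begin{equation}\label{hess}
|G_{K_j}''|\le\frac{C\,\one_{\cA_j\cap\cB_j}(x)}{(1+|U_j(x)|)\log K_j}.
\end{equation}

\subsection{Estimates on the smallest scale}
The following fields measure the overcrowded sites and the error in the law of mass action:
\[
b=|\eta|\one_{\{|\eta|\ge K_0\}},\qquad
H_j=\one_{\cA_j}\Big(|\cL_RU_j-R(U_j)|+\ell_1^{-d}\sum_{\text{reactions }\omega}r_\omega|\delta_\omega U_j|\Big).
\]

\begin{lemma}\label{lem_local}
We have $N^2\ns{\one_{\cA_1}\,\rho_1*b}\to0$ and $\ns{H_1}\to0$.
\end{lemma}
\begin{proof}
Write $\ell=\ell_1$. For $x\in\Z^d$ let $Q$ be the image under $\pi$ of the cube $\{|y-x|_\infty\le\ell^2\}$. It is a box with sides between $\ell^2$ and $3\ell^2$, and each of its points has at most $2^d$ preimages in the cube. The mass of $\rho_1(x-\cdot)$ outside the cube is $O(e^{-c\ell})$, which is smaller than any power of $N$.

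Let $n\in\N_0^P$ count the particles in $Q$. Given $n$, the law $\nu$ places these particles independently and uniformly in $Q$; we call this conditional law $\nu_n$. Suppose that $\Psi(x)\ge0$ depends only on the configuration in $Q$. Lemma \ref{lem_lsi} and \eqref{ent} give, for $\gamma>0$,
\begin{equation}\label{oneblock}
\ns{\Psi}\le\frac C\gamma\Big(\ell^{2d+4}N^{-2}+\sup_{x,n}\log\nu_n\big(e^{\gamma\Psi(x)}\big)\Big).
\end{equation}
We also use Chernoff's bound: a sum of independent variables in $[0,s]$, with total mean $\mu$, is at most $\mu/2$ with probability at most $e^{-\mu/(8s)}$.

\textbf{Estimate of $b$:} Let $x\in\cA_1$, so that $\rho_1(x-y)|W_0(y)|\le2K_1^2$ for every $y$. For $y=x$ this gives $|W_0(x)|\le\ell^{d+1}<K_0$, and hence $|\eta(x)|\le\ell^{d+1}$. For $y$ with $b(y)>0$ it gives $\rho_1(x-y)\le2K_1^2/K_0$. Thus the cube contributes at most $CK_1^2K_0^{-1}\Psi$ to $\one_{\cA_1}\,\rho_1*b$, where
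\[
\Psi=|n|\,\one_{\{|n|\ge K_0,\ |\eta(x)|\le\ell^{d+1}\}}.
\]
If $|n|\ge K_0$, then $\nu_n(|\eta(x)|\le\ell^{d+1})\le e^{-|n|/(8|Q|)}$. With $\gamma=(3\ell^2)^{-d}/16$ we get $\log\nu_n(e^{\gamma\Psi})\le e^{-c\ell}$, and \eqref{oneblock} gives $\ns{\Psi}\le C\ell^{4d+4}N^{-2}$. The exterior of the cube contributes at most $Ce^{-c\ell}\ns{\eta}$ to the norm. Altogether, $N^2\ns{\one_{\cA_1}\,\rho_1*b}\le CK_1^2/\ell\to0$.

\textbf{Estimate of $H_1$:} A reaction at $z$ does not change $W_0(z)$ if $|\eta(z)|>2K_0^2$. Therefore
\[
\sum_{\text{reactions}}r_\omega|\delta_\omega W_0(z)|\le\lambda(z):=C(1+|\eta(z)|)^m\one_{\{|\eta(z)|\le2K_0^2\}}\le CK_0^{2m}.
\]
For $z\in Q$ let $p(z)\le C\ell^{-d}$ be the total weight $\rho_1(x-y)$ of its preimages $y$ in the cube. Put $\tilde U=\sum_zp(z)W_0(z)$. Since $W_0$ and $\lambda$ are bounded by powers of $N$, we have $H_1\le\Psi+o(1)$ uniformly, where now
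\[
\Psi=\one_{\{|\tilde U|\le2K_1^2\}}\Big(\Big|\sum_zp(z)\cL_RW_0(z)-R(\tilde U)\Big|+\ell^{-d}\sum_zp(z)\lambda(z)\Big)\le CK_0^{2m}.
\]
Take $\gamma=cK_0^{-2m}$ with $\gamma\Psi\le1$. Then $\log\nu_n(e^{\gamma\Psi})\le2\gamma\nu_n(\Psi)$. By the choice of $J$, $K_0^{2m}\ell^{2d+4}\le CN$. In view of \eqref{oneblock}, it remains to show that $\nu_n(\Psi)\to0$ uniformly in $x$ and $n$.

Suppose first that $|n|>8K_1^2|Q|$. Removing particles does not increase $|\tilde U|=\sum_zp(z)\tau_{K_0}(|\eta(z)|)$. We keep only $\lceil8K_1^2|Q|\rceil<K_0$ of them. Then $|\tilde U|$ becomes a sum of independent variables in $[0,C\ell^{-d}]$ with total mean at least $4K_1^2$. Chernoff's bound gives $\nu_n(\Psi)\le CK_0^{2m}e^{-c\ell}$.

Suppose next that $|n|\le8K_1^2|Q|$. Then $G_{K_0}$ acts as the identity in $Q$, also after one reaction. Hence $\cL_RW_0(z)=\sum_rk_r(\eta(z))_{\alpha_r}(\beta_r-\alpha_r)$. Put $\bar n=n/|Q|$. For $z\ne z'$ and $|\alpha|,|\alpha'|\le m$, the factorial moments of the multinomial law are
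\[
\nu_n\big((\eta(z))_\alpha(\eta(z'))_{\alpha'}\big)=\frac{(n)_{\alpha+\alpha'}}{|Q|^{|\alpha+\alpha'|}}=\bar n^{\alpha+\alpha'}+O\Big(\frac{(\log N)^C}{|Q|}\Big).
\]
Also $\nu_n(|\eta(z)|^{2m})\le(\log N)^C$ and $\sum_zp(z)^2\le C\ell^{-d}$. Expanding the square, we obtain
\[
\nu_n\Big(\Big|\sum_zp(z)(\eta(z))_\alpha-\bar n^\alpha\Big|^2\Big)\le(\log N)^C\ell^{-d}.
\]
We apply this to $\alpha=\alpha_r$ and to $|\alpha|=1$. Since $R$ has Lipschitz constant at most $(\log N)^C$ on $\{|u|\le8K_1^2\}$, it follows that $\nu_n(\Psi)\le(\log N)^C\ell^{-d/2}$.
\end{proof}

\subsection{Estimates under the nested cut-off functions}
We introduce the fluxes and the quadratic variations
\[
F_1=D\nabla U_1,\qquad F_{j+1}=\rho_{j+1}*\big(G_{K_j}'(U_j)F_j\big),\qquad\Gamma_j=\sum_{\text{jumps }\omega}r_\omega|\delta_\omega U_j|^2,
\]
and the control fields
\[
Z_1=Y_1+\one_{\cA_1}\,\rho_1*b,\qquad Z_{j+1}=Y_{j+1}+\rho_{j+1}*Z_j .
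\]
Lemmas \ref{lem_grad} and \ref{lem_local} give
\begin{equation}\label{Z}
\ns{Z_j}\le CN^{-2}.
\end{equation}

\begin{proposition}\label{prop_cut}
The following hold for $1\le j\le J$.
\begin{enumerate}
\item[(i)] On $\cA_j$, \ $|\nabla U_j|^2+|F_j|^2+\ell_1^{1/2}\Gamma_j\le C(1+|U_j|)(\theta_j+Z_j)$.
\item[(ii)] If $j<J$, then $\theta_j\,\rho_{j+1}*\one_{\cB_j}\le CZ_{j+1}$ on $\cA_{j+1}$.
\item[(iii)] $N\ns{\one_{\cA_j}(F_j-D\nabla V_j)}\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Statements (i) and (ii) concern a fixed configuration. Let $(X_j,X_j^\circ)$ be one of the three pairs
\[
(\nabla U_j,\nabla V_j),\qquad(F_j,D\nabla V_j),\qquad
\Big(\big(\ell_1^{1/4}r_\omega^{1/2}\delta_\omega U_j\big)_\omega,\ \big(\ell_1^{1/4}r_\omega^{1/2}\delta_\omega V_j\big)_\omega\Big).
\]
In the last pair, $\omega$ runs over the jumps and we use the $\ell^2$ norm in $\omega$. In each case
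\[
X_{j+1}=\rho_{j+1}*(M_jX_j),\qquad X_{j+1}^\circ=\rho_{j+1}*X_j^\circ,
\]
with linear maps $M_j(x)$ that satisfy \eqref{M}. Moreover,
\begin{equation}\label{lin}
|X_j^\circ|^2\le Cq_j^2(\theta_j+Y_j).
\end{equation}
For the first two pairs this is Lemma \ref{lem_grad}. For the third, a jump from $z$ changes $V_j(x)$ by at most $C\ell_j^{-1}\sum_{\pi y=z}\bar\rho_j(x-y)$. So $|X_j^\circ|^2\le C\ell_1^{1/2}\ell_j^{-d-2}|V_j|$, and \eqref{scales} applies.

We prove by induction that, on $\cA_j$,
\begin{align}
q_j^2&\le C(1+|U_j|)\quad\text{wherever }Z_j<\theta_{j-1},\label{h1}\\
|X_j-X_j^\circ|^2&\le Cq_j^2Z_j,\label{h2}\\
|X_j|^2&\le C(1+|U_j|)(\theta_j+Z_j).\label{h3}
\end{align}
The last estimate is (i). Where $Z_j<\theta_{j-1}$, it follows from \eqref{lin}, \eqref{h1} and \eqref{h2}. So it needs a separate proof only where $Z_j\ge\theta_{j-1}$.

\textbf{The case $j=1$:} We have $|V_1|\le|U_1|+\rho_1*b$, which gives \eqref{h1}. For the first two pairs, $|W_0-\eta|\le2b$ implies
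\begin{equation}\label{base}
|X_1-X_1^\circ|\le C\rho_1*b .
\end{equation}
Since $\rho_1*b\le q_1^2$, this gives \eqref{h2}. Also $|X_1|\le C$ on $\cA_1$ by \eqref{elem}, which gives \eqref{h3} where $Z_1\ge1$.

For the third pair, a jump from $z$ to $z'$ has $\delta_\omega W_0=\delta_\omega\eta$ unless $b(z)+b(z')>0$. In the latter case $r_\omega\le C(b(z)+b(z'))$. By \eqref{kernel}, $|X_1-X_1^\circ|^2\le C\ell_1^{1/2-d}\rho_1*b$, which gives \eqref{h2}. It also gives $|X_1|^2\le C(|U_1|+\rho_1*b)$, and hence \eqref{h3} where $Z_1\ge1$.

\textbf{Induction step for \eqref{h1}, and proof of (ii):} Assume \eqref{h1}--\eqref{h3} for some $j<J$, and fix $x\in\cA_{j+1}$. We denote by $\mathsf P$ the probability measure $\rho_{j+1}(x-\cdot)$ on $\Z^d$ and by $\mathsf E$ its expectation. Then
\[
\mathsf E|W_j|=|U_{j+1}(x)|,\qquad\mathsf Eq_j^2=q_{j+1}(x)^2,\qquad\mathsf EY_j\le\mathsf EZ_j\le Z_{j+1}(x).
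\]
If $Z_{j+1}(x)\ge\theta_j$, then (ii) is trivial. Suppose that $Z_{j+1}(x)<\theta_j$, and let $\bar q$ be a median of $q_j$ under $\mathsf P$. The sets
\[
\{q_j\ge\bar q\},\qquad\{|W_j|\le4|U_{j+1}(x)|\},\qquad\{Z_j<\theta_{j-1}\}
\]
have probabilities at least $1/2$, $3/4$ and $1-\theta_j/\theta_{j-1}$. So they have a common point $y$. There $|W_j(y)|\le8K_{j+1}^2<K_j$, so that $U_j(y)=W_j(y)$ and $y\in\cA_j$. By \eqref{h1} at $y$,
\begin{equation}\label{median}
\bar q^{\,2}\le C(1+|U_{j+1}(x)|)\le CK_{j+1}^2 .
\end{equation}
Lemma \ref{lem_poinc}, applied to $(q_j-\bar q)_\pm$, gives $\mathsf E(q_j-\bar q)^2\le C\ell_{j+1}^2\theta_j\le1$. Therefore $q_{j+1}(x)\le\bar q+1$, and \eqref{h1} holds for $j+1$.

For $s\ge\bar q$ we claim that
\[
|\nabla(q_j-s)_+|^2\le CY_j+C\theta_j\one_{\{q_j\ge s-1\}}.
\]
Indeed, the left-hand side is at most $C(\theta_j+Y_j)$ by Lemma \ref{lem_grad}. If it is nonzero at a point where $q_j<s-1$, then $|\nabla q_j|>1$ there, which forces $Y_j\ge\theta_j$.

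Let $p_k=\mathsf P(q_j\ge\bar q+2k)$. Lemma \ref{lem_poinc} with $s=\bar q+2k+1$, together with \eqref{scales}, yields
\[
p_{k+1}\le\mathsf E(q_j-s)_+^2\le C\ell_{j+1}^2Z_{j+1}(x)+C\ell_j^{-1/10}p_k .
\]
Since $Z_{j+1}\ge N^{-2}$, there is a $k$ independent of $N$ with $p_k\le C\ell_{j+1}^2Z_{j+1}(x)$. On $\cB_j$ we have $q_j^2\ge K_j/2$. By \eqref{median} and $K_{j+1}^2/K_j\to0$, it follows that $\cB_j\subset\{q_j\ge\bar q+2k\}$. Thus $\theta_j\mathsf P(\cB_j)\le C\ell_{j+1}^2\theta_jZ_{j+1}(x)$, which proves (ii).

\textbf{Induction step for \eqref{h2} and \eqref{h3}:} Off $\cB_j$ we have $M_j=\mathrm{Id}$, and the point lies in $\cA_j$. On $\cB_j$ we use \eqref{M}, \eqref{h3} and \eqref{lin}. This gives, everywhere,
\begin{equation}\label{split}
|M_jX_j-X_j^\circ|\le\one_{\cA_j}|X_j-X_j^\circ|+C\one_{\cB_j}q_j(\theta_j+Z_j)^{1/2}.
\end{equation}
By \eqref{h2}, the Cauchy--Schwarz inequality and (ii),
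\[
|X_{j+1}-X_{j+1}^\circ|^2(x)\le C\,\mathsf Eq_j^2\;\mathsf E(Z_j+\theta_j\one_{\cB_j})\le Cq_{j+1}(x)^2Z_{j+1}(x).
\]
Next, \eqref{M} and \eqref{h3} give, everywhere,
\begin{equation}\label{MX}
|M_jX_j|^2\le C(1+|W_j|)(\theta_j+Z_j).
\end{equation}
Hence $|X_{j+1}|^2\le C(1+|U_{j+1}|)(\theta_j+Z_{j+1})$. Where $Z_{j+1}\ge\theta_j$, this is \eqref{h3} for $j+1$. The induction is complete.

\textbf{Proof of (iii):} For $j=1$ we use \eqref{base} and Lemma \ref{lem_local}. By \eqref{split}, (ii) and the Cauchy--Schwarz inequality,
\[
\ns{\one_{\cA_{j+1}}(X_{j+1}-X_{j+1}^\circ)}\le\ns{\one_{\cA_j}(X_j-X_j^\circ)}+C\ns{\one_{\cB_j}q_j^2}^{1/2}\ns{Z_{j+1}}^{1/2}.
\]
By \eqref{tail} and \eqref{Z}, the last term is at most $CN^{-1}(\log K_j)^{-1/2}$, and $K_j\to\infty$.
\end{proof}

\subsection{The equation for the cut-off concentration}
We now apply a last cut-off, whose height does not depend on $N$.

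\begin{proposition}\label{prop_eq}
Fix $K\ge4$ and put $w=G_K(U_J)$ and $\Phi=NG_K'(U_J)F_J$. Then
\begin{equation}\label{eq_w}
w(t)=w(0)+\int_0^t\Big(\dv^N\Phi+G_K'(u^N)R(u^N)+\mathcal E\Big)\,ds+\mathcal M(t),
\end{equation}
with the following properties.
\begin{enumerate}
\item[(i)] $\ns{\mathcal E}\le C/\log K+o(1)$, and $\E\sup_{t\le T}\av{|\mathcal M(t)|^2}\to0$.
\item[(ii)] $\ns{|\Phi|^2+|\nabla^Nw|^2}\le C_K$, and $\ns{\Phi-G_K'(u^N)D\nabla^Nu^N}\to0$.
\item[(iii)] Uniformly in $t\le T$, $\E\av{|w-G_K(u^N)|}\to0$ and $\E\av{|w-u^N|}\le C/\log K+o(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal M(t)=w(t)-w(0)-\int_0^t(N^2\cL_0+\cL_R)w\,ds$, which is a local martingale at each site. Then \eqref{eq_w} holds with
\[
\mathcal E=\big(N^2\cL_0w-\dv^N\Phi\big)+\big(\cL_Rw-G_K'(u^N)R(u^N)\big).
\]

\textbf{Estimate of the diffusion part:} Put $E_j=\cL_0U_j-\dv F_j$. If $b$ vanishes at $y$ and at its neighbours, then $\cL_0W_0(y)=D\Delta W_0(y)$. Otherwise, both sides are bounded by $C\sum_{|y'-y|\le1}b(y')$. Thus $|E_1|\le C\rho_1*b$.

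The discrete product rule gives
\begin{equation}\label{ito}
\cL_0W_j=\dv\big(G_{K_j}'(U_j)F_j\big)+G_{K_j}'(U_j)E_j+\mathcal I_j,
\end{equation}
where
\[
\mathcal I_j(x)=\sum_{\text{jumps}}r_\omega\big(\delta_\omega W_j-G_{K_j}'(U_j)\delta_\omega U_j\big)(x)-\sum_a\big(\nabla_a[G_{K_j}'(U_j)]\,F_j^a\big)(x-e_a).
\]
By Taylor's formula, \eqref{hess} and Proposition \ref{prop_cut}(i),
\begin{equation}\label{itobound}
|\mathcal I_j(x)|\le\frac C{\log K_j}\sum_{|y-x|\le1}\big(\theta_j\one_{\cB_j}+Z_j\big)(y).
\end{equation}
For $j<J$ we convolve \eqref{ito} with $\rho_{j+1}$ and use Proposition \ref{prop_cut}(ii). The result is
\[
\one_{\cA_{j+1}}|E_{j+1}|\le C\rho_{j+1}*(\one_{\cA_j}|E_j|)+\frac{C}{\log K_j}Z_{j+1}.
\]
Lemma \ref{lem_local}, \eqref{Z} and induction give $N^2\ns{\one_{\cA_J}E_J}\to0$.

For $j=J$, both \eqref{ito} and \eqref{itobound} remain valid with $K$ and $w$ in place of $K_J$ and $W_J$, if the indicator in \eqref{itobound} is replaced by $1$. This is because $\{|U_J|\le2K^2\}\subset\cA_J$ for large $N$. Since $N^2\theta_J\to0$ by \eqref{scales}, we obtain
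\[
\ns{N^2\cL_0w-\dv^N\Phi}\le C/\log K+o(1).
\]

\textbf{Estimate of the reaction part:} By Taylor's formula, \eqref{elem} and \eqref{hess},
\begin{equation}\label{react}
|\cL_RW_j-G_{K_j}'(U_j)R(U_j)|\le CH_j,\qquad\ell_1^{-d}\sum_{\text{reactions}}r_\omega|\delta_\omega W_j|\le CH_j .
\end{equation}
Let $j<J$ and $x\in\cA_{j+1}$. For all $y$,
\[
\big|G_{K_j}'(U_j(y))R(U_j(y))-R(U_{j+1}(x))\big|\le(\log N)^C\,|W_j(y)-U_{j+1}(x)|.
\]
For $y\notin\cB_j$ this is the local Lipschitz bound for $R$. For $y\in\cB_j$ the left-hand side is at most $(\log N)^C$, while $|W_j(y)-U_{j+1}(x)|\ge K_j/2-2K_{j+1}^2\ge1$.

We average in $y$ with the weight $\rho_{j+1}(x-y)$, for which $U_{j+1}(x)$ is the mean of $W_j$. By \eqref{MX}, $|\nabla W_j|^2\le CK_j^2(\theta_j+Z_j)$. So Lemma \ref{lem_poinc} and \eqref{react} give
\[
H_{j+1}\le C\rho_{j+1}*H_j+(\log N)^C\,\ell_{j+1}(\theta_j+Z_{j+1})^{1/2}.
\]
The norm $\ns{\cdot}$ of the last term is at most $(\log N)^C(\ell_j^{-1/20}+N^{-1/6})$. By Lemma \ref{lem_local} and induction, $\ns{H_J}\to0$.

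Estimate \eqref{react} also holds for $j=J$ with $K$ and $w$ in place of $K_J$ and $W_J$. The function $G_K'R$ is globally Lipschitz. With \eqref{close}, this shows that $\ns{\cL_Rw-G_K'(u^N)R(u^N)}\to0$.

\textbf{Estimate of the martingale:} The predictable quadratic variation of $\mathcal M$ grows at a rate of at most
\[
CN^2\one_{\{|U_J|\le2K^2\}}\Gamma_J+CH_J\le C_K\ell_1^{-1/2}N^2(\theta_J+Z_J)+CH_J .
\]
The right-hand side tends to zero in $\ns{\cdot}$. Doob's inequality completes the proof of (i).

\textbf{Proof of (ii) and (iii):} Proposition \ref{prop_cut}(i) gives $|\Phi|^2+|\nabla^Nw|^2\le C_KN^2(\theta_J+Z_J)$, and hence the first bound. By Proposition \ref{prop_cut}(iii) we may replace $F_J$ by $D\nabla u^N$ in $\Phi$. Lemma \ref{lem_grad} yields
\[
\ns{(G_K'(U_J)-G_K'(u^N))D\nabla^Nu^N}\le C\ns{|G_K'(U_J)-G_K'(u^N)|^2q_J^2}^{1/2}.
\]
This tends to zero by \eqref{close}, since $G_K'$ is bounded and Lipschitz and $q_J^2$ is uniformly integrable by \eqref{tail}. Statement (iii) follows from \eqref{close} and \eqref{tail}.
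\end{proof}

\section{Strong convergence of the coarse-grained concentrations}\label{sec_conv}

With equation \eqref{eq_w} in hand, the argument of \cite{Bha24} can be carried out in expectation.

\begin{theorem}\label{thm_tight}
Assume (A1)--(A3). Then the laws of $u^N$ are tight in $L^1((0,T)\times\T)^P$ for every $T$. Consequently, they are tight in $L^1_{\mathrm{loc}}([0,\infty);L^1(\Omega))^P$.
\end{theorem}
\begin{proof}
Fix $K\ge4$ and $0<h<T$, and write $w_h(t)=w(t+h)-w(t)$. We subtract \eqref{eq_w} at the times $t+h$ and $t$, multiply by $w_h(t)$ and sum by parts. Since $w$ and $G_K'R$ are bounded by $C_K$,
\begin{multline*}
\av{|w_h(t)|^2}\le C\int_t^{t+h}\av{|\Phi(s)|^2}^{1/2}\av{|\nabla^Nw_h(t)|^2}^{1/2}\,ds\\
+C_K\int_t^{t+h}\big(1+\av{|\mathcal E(s)|}\big)\,ds+C_K\sup_{s\le T}\av{|\mathcal M(s)|}.
\end{multline*}
We integrate over $t\in(0,T-h)$ and take expectations. Fubini's theorem and Proposition \ref{prop_eq}(i),(ii) give
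\[
\E\int_0^{T-h}\av{|w_h(t)|^2}\,dt\le C_Kh+o(1),
\]
uniformly in $h$. The part that was cut off is controlled by Proposition \ref{prop_eq}(iii). Hence
\begin{equation}\label{shift}
\E\int_0^{T-h}\av{|u^N(t+h)-u^N(t)|}\,dt\le C_K\sqrt h+\frac C{\log K}+o(1).
\end{equation}
In the space variable, Lemma \ref{lem_grad} and \eqref{ent} give $\ns{u^N}+\ns{\nabla^Nu^N}\le C$.

Let $\Pi_n$ be the averaging projection onto a uniform partition of $(0,T)\times\T$ into $n^{d+1}$ boxes. The last two estimates imply
\[
\limsup_{N\to\infty}\ns{u^N-\Pi_nu^N}\le C_Kn^{-1/2}+C/\log K .
\]
The right-hand side becomes arbitrarily small if we first choose $K$ and then $n$. The range of $\Pi_n$ is finite-dimensional and $\ns{\Pi_nu^N}\le C$. So for every $\varepsilon>0$ there are finitely many balls of radius $\varepsilon$ in $L^1$ whose union contains $u^N$ with probability at least $1-\varepsilon$, for all large $N$. In a complete separable metric space, this implies tightness.
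\end{proof}

\section{The macroscopic problem}\label{sec_macro}

\subsection{Derivation of the reaction--diffusion system}

\begin{theorem}\label{thm_limit}
Assume (A1)--(A3). Every limit point of the laws of $u^N$ is concentrated on global renormalized solutions of \eqref{macro} with initial value $u^0$.
\end{theorem}

By \eqref{empirical} and \eqref{mass}, the space-time empirical measures of the particles have the same limits as $u^N$. The notion of solution is that of \cite{Fis15}.

\begin{definition}\label{def_ren}
A function $u:(0,\infty)\times\Omega\to\R_+^P$ is a global renormalized solution of \eqref{macro} if, for every $T$, we have $u_i\in L^\infty(0,T;L^1(\Omega))$ and $\sqrt{u_i}\in L^2(0,T;H^1(\Omega))$, and
\begin{multline}\label{ren}
\int_0^T\!\!\int_\Omega\Big[\xi(u)\partial_t\psi-\sum_iD_i\nabla u_i\cdot\nabla\big(\partial_i\xi(u)\psi\big)+\sum_i\partial_i\xi(u)R_i(u)\psi\Big]\\
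+\int_\Omega\xi(u^0)\psi(0)=0
\end{multline}
for all $\psi\in C_c^\infty([0,T)\times\overline\Omega)$ and all $\xi\in C^\infty(\R_+^P)$ with compactly supported gradient.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm_limit}]
Fix $T$ and a subsequence along which $u^N$ converges in law to $u$.

\textbf{Regularity of the limit:} Put $s_i^N=(\ell_J^{-d}+u_i^N)^{1/2}$ and
\[
\mathcal F_N=\|u^N\|_{L^\infty(0,T;L^1)}+\sum_i\|\nabla^Ns_i^N\|^2_{L^2((0,T)\times\T)}.
\]
These random variables are tight, by \eqref{mass}, \eqref{grad} and $N^2\theta_J\to0$. We apply Skorokhod's theorem to a further subsequence of $(u^N,\mathcal F_N)$. This gives copies for which, almost surely, $u^N\to u$ in $L^1$ and $\mathcal F_N$ is bounded. Then $u\in L^\infty(0,T;L^1)$, $s_i^N\to\sqrt{u_i}$ strongly in $L^2$, and $\nabla^Ns_i^N\rightharpoonup\nabla\sqrt{u_i}$ weakly in $L^2$. In particular $\sqrt{u_i}\in L^2(0,T;H^1)$.

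\textbf{The equation for $G_K(u)$:} For $\psi\in C_c^\infty([0,T)\times\T;\R^P)$ set
\begin{multline*}
\mathfrak D_K(\psi)=\int_0^T\!\!\int_\T\Big[G_K(u)\cdot\partial_t\psi-G_K'(u)D\nabla u:\nabla\psi+G_K'(u)R(u)\cdot\psi\Big]\\
+\int_\T G_K(u^0)\cdot\psi(0).
\end{multline*}
Let $\mathfrak D_K^N(\psi)$ be the same expression with $u^N$ and $\nabla^Nu^N$ in place of $u$ and $\nabla u$. We have
\[
\nabla_a^Nu_i^N=\big(s_i^N+s_i^N(\cdot+e_a/N)\big)\nabla_a^Ns_i^N,
\]
and $G_K'(u^N)\to G_K'(u)$ boundedly and in measure. Hence $\mathfrak D_K^N(\psi)\to\mathfrak D_K(\psi)$ almost surely for the copies.

On the original probability space, we test \eqref{eq_w} with $\psi$ and integrate by parts in space and time. The martingale enters only through $\iint\mathcal M\cdot\partial_t\psi$. We use Proposition \ref{prop_eq} to replace $w$ and $\Phi$, and we use (A3) and \eqref{empirical} at $t=0$. If $\|\psi\|_\infty\le1$, this gives
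\[
|\mathfrak D_K^N(\psi)|\le\|\mathcal E\|_{L^1}+\|w(0)-u^N(0)\|_{L^1}+\|u^0-G_K(u^0)\|_{L^1}+\varepsilon_N(\psi),
\]
where $\varepsilon_N(\psi)\to0$ in probability. The first three terms do not depend on $\psi$. Their expectation is at most $\kappa_K+o(1)$, where
\[
\kappa_K=\frac C{\log K}+\|u^0-G_K(u^0)\|_{L^1}\to0\qquad\text{as }K\to\infty .
\]
Choose a sequence $(\psi_k)$ that is $C^1$-dense among the test functions with $\|\psi\|_\infty\le1$. Letting $N\to\infty$, we get $\E\min(1,\max_{k\le n}|\mathfrak D_K(\psi_k)|)\le\kappa_K$ for every $n$. By monotone convergence, the quantity $\|\mathfrak D_K\|=\sup_{\|\psi\|_\infty\le1}|\mathfrak D_K(\psi)|$ satisfies $\E\min(1,\|\mathfrak D_K\|)\le\kappa_K$. Therefore $\|\mathfrak D_K\|\to0$ almost surely along a sequence $K\to\infty$.

\textbf{Removal of the cut-off:} Fix a realization with this property, and let $\xi$ be as in Definition \ref{def_ren}. Take $K$ so large that $\nabla\xi$ is supported in $\{|u|<K\}$. Then $\xi$ is constant on the connected set $\{u\in\R_+^P:|u|\ge K\}$, which $G_K$ maps into itself. Hence
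\[
\xi(G_K(u))=\xi(u),\qquad(\nabla\xi)(G_K(u))=\nabla\xi(u),
\]
and $G_K'=\mathrm{Id}$ on the support of $\nabla\xi$.

We apply Lemma \ref{lem_chain} to $G_K(u)$, with flux $G_K'(u)D\nabla u$ and source $G_K'(u)R(u)$. It shows that the left-hand side of \eqref{ren}, taken over $\T$, is at most $C\|\nabla\xi\|_\infty\|\psi\|_\infty\|\mathfrak D_K\|$ in absolute value, for Lipschitz $\psi$ vanishing near $t=T$. This left-hand side does not depend on $K$, so it is zero. Finally, $u$ is even in each coordinate. Taking for $\psi$ the even extension of a test function on $\overline\Omega$, we obtain \eqref{ren}.
\end{proof}

\subsection{On uniqueness and convergence of the whole sequence}
We use the following case of the weak--strong uniqueness theorem of \cite{Fis17}. Let $\Omega$ be a bounded Lipschitz domain. Let $R$ be locally Lipschitz, with $R_i(u)\ge0$ when $u_i=0$, and with $\sum_iR_i(u)\log(u_i/\bar c_i)\le0$ on $(0,\infty)^P$. If \eqref{macro} has a classical solution that is Lipschitz and strictly positive on $[0,T]\times\overline\Omega$, then every renormalized solution with the same initial value coincides with it on $(0,T)$.

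\begin{theorem}\label{thm_lln}
Let the network be complex balanced, and assume (A2) and (A3). Suppose that \eqref{macro} has a classical solution $\bar u$ that is Lipschitz and strictly positive on $[0,T]\times\overline\Omega$. Then $u^N\to\bar u$ in $L^1((0,T)\times\Omega)^P$ in probability. Moreover, for every $t\in[0,T]$ and $\psi\in C(\overline\Omega)$,
\[
N^{-d}\sum_{z\in\Lambda_N}\eta_t(z)\,\psi(z/N)\longrightarrow\int_\Omega\bar u(t)\,\psi\qquad\text{in probability.}
\]
\end{theorem}
\begin{proof}
Mass-action rates are locally Lipschitz and satisfy the sign condition. By $\log s\le s-1$ and complex balance,
\[
\sum_iR_i(u)\log\frac{u_i}{\bar c_i}\le\sum_rk_r\big[\bar c^{\,\alpha_r-\beta_r}u^{\beta_r}-u^{\alpha_r}\big]=0 .
\]
By Theorems \ref{thm_tight} and \ref{thm_limit} and the uniqueness theorem, $u^N$ converges in law on $(0,T)\times\Omega$ to the deterministic function $\bar u$. Hence it converges in probability.

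Let $\psi$ be smooth on $\T$. Equation \eqref{eq_w} and Proposition \ref{prop_eq} give, uniformly in $s,t\le T$,
\[
\E\Big|\int_\T\big(u^N(s)-u^N(t)\big)\psi\Big|\le\|\psi\|_{C^1}\Big(C_K|s-t|^{1/2}+\frac C{\log K}+o(1)\Big).
\]
We average over $s$ in an interval of length $h$ that contains $t$. Then we let $N\to\infty$, $h\to0$ and $K\to\infty$, in this order. Since $\bar u$ is continuous, $\int_\T u^N(t)\psi\to\int_\T\bar u(t)\psi$ in probability, where $\bar u$ is extended evenly. By \eqref{empirical} and \eqref{mass}, the same holds with $\eta_t$ in place of $u^N(t)$, and then for all continuous $\psi$.
\end{proof}

\begin{remark}
Theorems \ref{thm_tight} and \ref{thm_limit} do not require a classical solution. When none is available, they give convergence in law along subsequences. We do not claim that the limit is then unique or deterministic.
\end{remark}

\appendix
\section{Appendix}

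\begin{lemma}[Weighted Poincar\'e inequality]\label{lem_poinc}
Let $\mathsf E$ be the expectation for the weight $\rho_j(x-\cdot)$. For bounded functions $g$ on $\Z^d$,
\[
\mathsf E|g-\mathsf Eg|^2\le C\ell_j^2\,\mathsf E|\nabla g|^2 .
\]
If $g$ is scalar and vanishes on a set of weight at least $1/2$, then $\mathsf Eg^2\le C\ell_j^2\,\mathsf E|\nabla g|^2$.
\end{lemma}
\begin{proof}
Take $x=0$ and $p=e^{-1/\ell_j}$. The kernel $\rho_j$ is comparable to the normalized product of the weights $p^{|y_a|}$. The inequality is stable under products and under bounded changes of the weight, so it suffices to treat $p^{|y|}$ on $\Z$. For $y>0$,
\[
p^{y/2}(g(y)-g(0))=\sum_{0\le z<y}p^{(y-z)/2}\,p^{z/2}\nabla g(z).
\]
Young's convolution inequality and $\sum_{k\ge0}p^{k/2}\le C\ell_j$ give the required bound, and $y<0$ is similar. For the second statement, note that $(\mathsf Eg)^2\le\frac12\mathsf Eg^2$.
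\end{proof}

\begin{lemma}[Entropy inequality in a box]\label{lem_lsi}
Let $Q\subset\Lambda_N$ be a box with sides at most $L$. Let $\nu_n$ be the marginal of $\nu$ on $Q$, conditioned on the particle numbers $n\in\N_0^P$. If $\Psi\ge0$ depends only on the configuration in $Q$, then for all $\gamma>0$,
\[
\E\Psi(\eta_t)\le\frac1\gamma\Big(CL^2\sum_{z\in Q}\cD_t(z)+\sup_n\log\nu_n(e^{\gamma\Psi})\Big).
\]
\end{lemma}
\begin{proof}
The uniform measure $\mu$ on $Q$ satisfies the logarithmic Sobolev inequality
\[
\operatorname{Ent}_\mu(g^2)\le CL^2\sum_{z\in Q}\mu(z)\sum_{z'\sim z,\ z'\in Q}(g(z')-g(z))^2,
\]
and this inequality passes to products with the same constant \cite{DS96}. Let $f$ be the marginal density of $f_t$ on $Q$. We apply the product inequality to $\sqrt f$ as a function of the particle positions, and obtain
\[
\operatorname{Ent}_{\nu_n}(f)\le CL^2\sum_i\sum_{z\sim z'\text{ in }Q}\nu_n\Big(\eta_i(z)\big(\sqrt{f(\eta-\one_{i,z}+\one_{i,z'})}-\sqrt{f(\eta)}\big)^2\Big).
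\]
The entropy inequality gives $\gamma\nu_n(f\Psi)\le\operatorname{Ent}_{\nu_n}(f)+\nu_n(f)\log\nu_n(e^{\gamma\Psi})$. We average over $n$ and use \eqref{poisson}. The convexity of $(a,b)\mapsto(\sqrt a-\sqrt b)^2$ allows us to replace $f$ by $f_t$ in the resulting Dirichlet form.
\end{proof}

The last lemma is a periodic version of the chain rule used in \cite{Fis15}.

\begin{lemma}[Chain rule with a defect]\label{lem_chain}
Let $w\in L^2(0,T;H^1(\T))^P$ and $w^0$ be bounded, with values in $\R_+^P$. Let $\Phi\in L^2$ and $g\in L^1$. Suppose that
\[
\Big|\int_0^T\!\!\int_\T(w\cdot\partial_t\psi-\Phi:\nabla\psi+g\cdot\psi)+\int_\T w^0\cdot\psi(0)\Big|\le\kappa\|\psi\|_\infty
\]
for all $\psi\in C_c^\infty([0,T)\times\T;\R^P)$. Let $\xi$ be smooth with compactly supported gradient. Then, for every scalar Lipschitz function $\psi$ that vanishes near $t=T$,
\begin{multline*}
\Big|\int_0^T\!\!\int_\T\Big[\xi(w)\partial_t\psi-\sum_i\Phi_i\cdot\nabla\big(\partial_i\xi(w)\psi\big)+\sum_i\partial_i\xi(w)g_i\psi\Big]+\int_\T\xi(w^0)\psi(0)\Big|\\
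\le C\kappa\|\nabla\xi\|_\infty\|\psi\|_\infty .
\end{multline*}
\end{lemma}
\begin{proof}
For $t<0$ set $w=w^0$, $\Phi=0$ and $g=0$. Extend $\psi$ to negative times with compact support and the same supremum. By the Riesz representation theorem, $\partial_tw=\dv\Phi+g+\mu$ on $(-\infty,T)\times\T$, with a measure $\mu$ of total variation at most $C\kappa$.

We mollify this equation in space and in time, apply the classical chain rule and test with $\psi$. The term containing $\mu$ is bounded by $C\kappa\|\nabla\xi\|_\infty\|\psi\|_\infty$. We first remove the time mollification. This is possible because the spatial mollification $w_\varepsilon$ and its gradient are bounded. The negative times then contribute exactly $\int_\T\xi(w_\varepsilon^0)\psi(0)$. Finally we let $\varepsilon\to0$, using $w_\varepsilon\to w$ in $L^2(0,T;H^1)$, $\Phi_\varepsilon\to\Phi$ in $L^2$ and $g_\varepsilon\to g$ in $L^1$.
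\end{proof}

\end{document}
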